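\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\CC}{\mathcal C}
\newcommand{\Nb}{\overline N}
\newcommand{\Pb}{\overline P}
\newcommand{\nb}{\bar n}
\newcommand{\bs}{\backslash}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Parabolic induction, restriction and second adjointness\\ via Harish-Chandra's Schwartz algebra}
\author{Claude}
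\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study parabolic induction for smooth Fr\'echet modules over the Harish-Chandra Schwartz algebra of a real reductive group. We shall prove that Bernstein's second adjoint theorem holds for these modules, with Bernstein's geometric unit, for every group and every parabolic subgroup, and with no admissibility hypothesis. It follows that parabolic restriction is exact, and that it is adjoint to parabolic induction on both sides. The second adjoint theorem was predicted by Clare, Crisp and Higson. It was known for $\mathrm{SL}(2,\mathbb R)$ and for representations of finite length.
\end{abstract}

\section{Introduction}

Let $G$ be a real reductive group and let $P=LN$ be a parabolic subgroup. Clare, Crisp and Higson \cite{CCH1} studied parabolic induction from $L$ to $G$ by means of the Hilbert module $C^*_r(G/N)$. They constructed a $C^*_r(G)$-valued inner product on the conjugate module, and from it a functor of parabolic restriction. On tempered unitary Hilbert space representations this functor is both left and right adjoint to induction; see \cite[Theorem 8.8]{CCH1} and \cite{CCH2}.

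That theorem has two limitations. It does not extend from Hilbert spaces to Hilbert modules, where only a weaker ``local'' adjunction survives \cite{CCH2}. And its unit is not the geometric map, attached to the open set $\Nb LN\subseteq G$, that appears in Bernstein's second adjoint theorem for $p$-adic groups \cite{Be}. In \cite[Remark 8.9]{CCH1} it is predicted that the exact counterpart of Bernstein's theorem becomes true when $C^*_r(G)$ is replaced by Harish-Chandra's Schwartz algebra $\CC(G)$.

Our purpose is to prove this. We shall show in Theorem~\ref{thm-main} that for all smooth Fr\'echet modules $V$ over $\CC(L)$ and $X$ over $\CC(G)$, Bernstein's unit induces a bijection
\[
\Hom_G\bigl(\Ind_P^G V,\,X\bigr)\stackrel{\cong}{\longrightarrow}\Hom_L\bigl(V,\,\CC(\Nb\bs G)\otimes_G X\bigr).
\]
We shall deduce that the functor $\CC(N\bs G)\otimes_G-$ is exact and is a two-sided adjoint of $\Ind_P^G$. So the two-sided adjunction of \cite{CCH1,CCH2} holds for whole module categories, and at the level of bimodules, once one passes to Schwartz algebras.

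To our knowledge two cases were known. Crisp and Higson \cite{CH} formulated the statement precisely and proved it for $\mathrm{SL}(2,\mathbb R)$. Yom Din \cite{YD} proved second adjointness and exactness for general $G$, but only for representations of finite length, using Casselman's pairing. Finite length excludes $\CC(G)$ itself, continuous families of representations, and the smooth vectors in $L^2(G)$.

The main task is to construct the counit, which is a continuous map
\[
\varepsilon\colon\CC(G/N)\otimes_L\CC(\Nb\bs G)\longrightarrow\CC(G).
\]
We shall prescribe its Fourier transform as a finite sum of terms involving the standard intertwining operator from $P$ to $\Pb$. The terms have poles. We shall show that the poles cancel, with estimates that are uniform over all discrete series of all Levi subgroups. The unit-counit identities will then follow from Schur's lemma on the open Bruhat cell.

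Several ideas here come from elsewhere. The framework, and the idea of building the counit from the intertwining integral, are due to Crisp and Higson, who expected their approach to generalize. For $p$-adic groups, the link between second adjointness and intertwining operators is in Bezrukavnikov--Kazhdan \cite{BK}, modules over the Schwartz algebra are treated by Schneider--Zink \cite{SZ}, and maps like $\varepsilon$ are shown to preserve Schwartz spaces by Delorme--Harinck--Sakellaridis \cite{DHS}. For real groups, maps of this kind on $L^2$-spaces are constructed in \cite{DKKS}. Cancellation of poles in Weyl group sums is familiar from Harish-Chandra's theory of wave packets, and the open cell argument goes back to Bruhat.

The proof rests on substantial theorems of Harish-Chandra, Langlands, Knapp--Stein and Arthur, which are stated in Section~\ref{sec-input}. In the last section we shall compare $\varepsilon$ with the inner product of \cite{CCH1}.

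\section{Tempered Modules}

As in \cite[Section 3]{CCH1}, $G$ is the group of real points of a connected reductive group over $\mathbb R$, realized as a self-adjoint matrix group, and $K=G\cap O(n)$. The nuclear Fr\'echet algebra $\CC(G)$ contains $C_c^\infty(G)$ densely and embeds continuously in $C^*_r(G)$; see \cite[Chapter 7]{Wa1}. We write $(gfg')(x)=f(g^{-1}xg'^{-1})$.

\begin{definition}
A \emph{tempered $G$-module} is a smooth Fr\'echet representation of $G$ of moderate growth for which the action of $C_c^\infty(G)$ extends to a continuous action of $\CC(G)$. Morphisms are continuous equivariant linear maps.
\end{definition}

These are the $\mathsf{SF}$-modules over $\CC(G)$ of \cite{CH}. Closed submodules and Hausdorff quotients of tempered modules are tempered. So is the space $H^\infty$ of smooth vectors in a tempered unitary representation.

The symbol $\otimes$ will denote the completed projective tensor product. For a right module $Y$ and a left module $X$, we denote by $Y\otimes_GX$ the quotient of $Y\otimes X$ by the closed span of the elements $yg\otimes x-y\otimes gx$. The following lemma is from \cite{CH}, where the method is credited to Blanc and Brylinski.

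\begin{lemma}\label{lem-unital}
If $X$ is tempered, then the action map $\CC(G)\otimes_GX\to X$ is an isomorphism.
\end{lemma}

\begin{proof}
Fix $u\in C_c^\infty(G)$ with integral one, and let $s(x)\in\CC(G)\otimes X$ be the function $g\mapsto u(g)g^{-1}x$. Then $s$ is a continuous right inverse of the action map. If $f\in C_c^\infty(G)$ and $f_t(g)=u(g)f(gt)$, then $s(fx)=\int f_t\otimes tx\,dt$. In the balanced tensor product this equals $\int f_tt\otimes x\,dt=f\otimes x$. By density, $s$ is also a left inverse.
\end{proof}

\section{Parabolic Induction and Restriction}

Fix a parabolic subgroup $P=LN$ with self-adjoint Levi factor $L$, and let $\Pb=L\Nb$ be its opposite. Put $K_L=K\cap L$ and $\delta(\ell)=|\det\mathrm{Ad}_\ell|_{\mathfrak n}|$. Give $K$ total mass one, and normalize the other Haar measures so that
\[
dg=\delta(\ell)\,dk\,d\ell\,dn\quad (g=k\ell n),\qquad dg=\delta(\ell)^{-1}dk\,d\ell\,d\nb\quad (g=k\ell\nb).
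\]
Everything said about $P$ applies to $\Pb$, with $\delta^{-1}$ in place of $\delta$. The constructions in this section are essentially those of \cite{CH}; we include the short proofs for general $G$. We shall use Harish-Chandra's theorem \cite[\S7.2]{Wa1} that
\begin{equation}\label{eq-HC}
f\longmapsto\Bigl[\ell\mapsto\delta(\ell)^{1/2}\int_Nf(\ell n)\,dn\Bigr]
\end{equation}
is a continuous map from $\CC(G)$ to $\CC(L)$.

\subsection*{The Bimodules}

If $V$ is a tempered $L$-module, then $\Ind_P^GV$ is the space of smooth maps $\varphi\colon G\to V$ such that $\varphi(g\ell n)=\delta(\ell)^{-1/2}\ell^{-1}\varphi(g)$, with $G$ acting by left translation.

\begin{definition}
We denote by $\CC(G/N)$ the space of functions $h$ on $G/N$ for which the formula
\[
h_g(\ell)=\delta(\ell)^{1/2}h(g\ell)
\]
defines a smooth map $g\mapsto h_g$ from $G$ to $\CC(L)$. Thus $\CC(G/N)=\Ind_P^G\CC(L)$. The group $L$ acts on the right by $(h\ell)_g=h_g\ell$.

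We denote by $\CC(\Nb\bs G)$ the space of functions $a$ on $\Nb\bs G$ for which $a^*(g)=\overline{a(g^{-1})}$ lies in $\CC(G/\Nb)$, with the actions $\ell ag=(g^{-1}a^*\ell^{-1})^*$. We write $a^g(\ell)=\delta(\ell)^{1/2}a(\ell g^{-1})$, so that $a^g\in\CC(L)$.
\end{definition}

The smooth compactly supported functions are dense in both spaces.

\begin{lemma}\label{lem-ind}
The module $\Ind_P^GV$ is tempered, and the map $h\otimes v\mapsto[g\mapsto h_gv]$ is an isomorphism from $\CC(G/N)\otimes_LV$ to $\Ind_P^GV$.
\end{lemma}

\begin{proof}
Induction from $P$ preserves smoothness and moderate growth. For $f\in C_c^\infty(G)$ we have $(f\varphi)(k)=\int_Kf_{k,k'}\varphi(k')\,dk'$, where $f_{k,k'}$ is the image of $k^{-1}fk'$ under \eqref{eq-HC}. So the action extends continuously to $\CC(G)$. Restriction to $K$ identifies $\Ind_P^GV$ with the direct summand of $K_L$-invariants in $C^\infty(K)\otimes V$, naturally in $V$. The second assertion therefore follows from Lemma~\ref{lem-unital} for $L$.
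\end{proof}

\begin{definition}
The \emph{parabolic restrictions} of a tempered $G$-module $X$ are the tempered $L$-modules
\[
\Res^G_{\Pb}X=\CC(\Nb\bs G)\otimes_GX\quad\text{and}\quad\Res^G_PX=\CC(N\bs G)\otimes_GX.
\]
\end{definition}

\subsection*{Frobenius Reciprocity}

The formula $p(f)(y)=\int_{\Nb}f(\nb y)\,d\nb$ defines a continuous map of right $G$-modules $p\colon\CC(G)\to\CC(\Nb\bs G)$, by \eqref{eq-HC} for $\Pb$. Its range contains $C_c^\infty(\Nb\bs G)$. By Lemma~\ref{lem-unital} we obtain a natural continuous map
\[
q\colon X\longrightarrow\Res^G_{\Pb}X,\qquad q(fx)=p(f)\otimes x,
\]
with dense range. A change of variables gives
\begin{equation}\label{eq-q}
q(\ell\nb x)=\delta(\ell)^{-1/2}\ell\,q(x).
\end{equation}
For $a\in\CC(\Nb\bs G)$ and $\psi\in\Ind_{\Pb}^GV$, put
\[
\langle a,\psi\rangle=\int_Ka^k\psi(k)\,dk\in V.
\]
This pairing is continuous and $L$-equivariant, and the integration formula for $dg$ gives
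\begin{equation}\label{eq-pair}
\langle p(f),\psi\rangle=(f\psi)(e).
\end{equation}
Since $p$ has dense range, it follows that $\langle ag,\psi\rangle=\langle a,g\psi\rangle$.

\begin{proposition}\label{prop-frob}
The functor $\Res^G_{\Pb}$ is left adjoint to $\Ind^G_{\Pb}$.
\end{proposition}

\begin{proof}
Given $B\colon\Res^G_{\Pb}X\to V$, define $T\colon X\to\Ind_{\Pb}^GV$ by $(Tx)(g)=Bq(g^{-1}x)$, using \eqref{eq-q}. The map $B\mapsto T$ is injective because $q$ has dense range. Given any morphism $T$, put $B(a\otimes x)=\langle a,Tx\rangle$. Then $Bq(x)=(Tx)(e)$ by \eqref{eq-pair}, so the map is surjective.
\end{proof}

\subsection*{Bernstein's Unit}

Fix $u\in C_c^\infty(\Nb)$ with integral one. For $v\in V$, define $\varphi_v\in\Ind_P^GV$ by
\[
\varphi_v(\nb\ell n)=u(\nb)\,\delta(\ell)^{-1/2}\ell^{-1}v,
\]
and by zero outside the open cell $\Nb LN$.

\begin{lemma}\label{lem-cell}
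Let $V$ and $V'$ be tempered $L$-modules, and let $\beta\colon\Ind_P^GV\to V'$ be a continuous linear map with $\beta(\ell\nb\varphi)=\delta(\ell)^{-1/2}\ell\beta(\varphi)$. Then $v\mapsto\beta(\varphi_v)$ is a morphism of $L$-modules, and it is independent of $u$.
\end{lemma}

\begin{proof}
Define $\varphi_v^u$ by the same formula for arbitrary $u\in C_c^\infty(\Nb)$. The map $u\mapsto\beta(\varphi^u_v)$ is continuous and invariant under left translation, so it depends only on $\int u$. Next, $\ell\varphi_v^u=\delta(\ell)^{1/2}\varphi_{\ell v}^{u'}$, where $u'(\nb)=u(\ell^{-1}\nb\ell)$ has integral $\delta(\ell)^{-1}\int u$. Hence $\beta(\ell\varphi_v)=\delta(\ell)^{-1/2}\beta(\varphi_{\ell v})$, which gives the equivariance.
\end{proof}

\begin{definition}
\emph{Bernstein's unit} is the natural morphism
\[
\eta_V\colon V\longrightarrow\Res^G_{\Pb}\Ind_P^GV,\qquad\eta_V(v)=q(\varphi_v).
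\]
\end{definition}

\section{Results from Tempered Representation Theory}\label{sec-input}

The theorems in this section are quoted. They apply to $L$ as well as to $G$.

Fix a maximal abelian group $A_0$ of positive-definite matrices in $L$. Let $MA$ be the Langlands decomposition of a self-adjoint Levi subgroup containing $A_0$. Denote by $\cP(MA)$ the set of parabolic subgroups with this Levi factor, and put $W(A)=N_K(A)/(K\cap M)$. Fix an inner product on $\fa^*$ coming from an invariant form on $\mathfrak g$.

For $S\in\cP(MA)$, an irreducible square-integrable representation $\sigma$ of $M$, and $\lambda\in\fa^*$, we write
\[
\pi_S(\sigma,\lambda)=\Ind_S^G(\sigma\otimes e^{i\lambda}).
\]
In the compact picture it acts on a Hilbert space $H_S(\sigma)$ that does not depend on $\lambda$. The corresponding representations of $L$ will be written $\pi_Q^L(\sigma,\lambda)$.

Let $|\sigma|$ be the norm of the infinitesimal character. For $\gamma\in\widehat K$, let $e_\gamma$ be the isotypical projection and $|\gamma|^2$ the Casimir eigenvalue. Both $\dim\gamma$ and the number of $K$-types of norm at most $|\gamma|$ grow polynomially in $|\gamma|$.

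\begin{theorem}\label{thm-class}
\textup{(Harish-Chandra, Langlands; see \cite[Theorems 5.3, 5.9, 5.16 and 6.6]{CCH1}.)}
Every irreducible tempered representation is a summand of some $\pi_S(\sigma,\lambda)$. Two such induced representations are equivalent if their data $(MA,\sigma,\lambda)$ are $K$-conjugate, and are disjoint otherwise. If $\lambda$ has trivial stabilizer in $W(A)$, then $\pi_S(\sigma,\lambda)$ is irreducible.
\end{theorem}

\subsection*{Intertwining Operators}

For $S,S'\in\cP(MA)$, let $J_{S'|S}(\sigma,\lambda)$ be the standard intertwining operator. It is meromorphic in $\lambda\in\fa^*_{\mathbb C}$ on each $K$-type.

\begin{theorem}\label{thm-norm}
There are factorizations $J_{S'|S}=r_{S'|S}R_{S'|S}$, with $r_{S'|S}$ scalar, that have the following properties.
\begin{enumerate}[\rm (a)]
\item On each $K$-type, $R_{S'|S}(\sigma,\lambda)$ is holomorphic near $\fa^*$. For $\lambda\in\fa^*$ it is a unitary equivalence from $\pi_S(\sigma,\lambda)$ to $\pi_{S'}(\sigma,\lambda)$. Moreover $R_{S''|S'}R_{S'|S}=R_{S''|S}$.
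\item For each constant-coefficient differential operator $D$ on $\fa^*$ there are $C$ and $m$ such that, for all $\sigma$, $\gamma$ and $\lambda\in\fa^*$,
\[
\|D\,R_{S'|S}(\sigma,\lambda)e_\gamma\|\le C(1+|\sigma|+|\lambda|+|\gamma|)^m.
\]
\item Up to a positive constant depending only on Haar measures, $r_{S'|S}$ is the product of functions $r_\alpha(\sigma,\lambda)$ over the reduced roots $\alpha$ of $A$ that are positive for $S$ and negative for $S'$. These satisfy $r_{w\alpha}(w\sigma,w\lambda)=r_\alpha(\sigma,\lambda)$ for $w\in W(A)$.
\item Each $r_\alpha$ is a product of at most $\dim G$ factors of the forms
\[
\frac{2\pi}{z+j/2}\quad(j=1,2,\dots),\qquad\sqrt\pi\,\frac{\Gamma(z+\frac12)}{\Gamma(z+1)},\qquad\sqrt\pi\,\frac{\Gamma(z)}{\Gamma(z+\frac12)}.
\]
In each factor $z=ic\langle\lambda,\alpha\rangle$, with $c$ in a finite set of nonzero real numbers that depends only on $G$.
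\end{enumerate}
\end{theorem}

For (a), (c) and (d) see \cite[Theorem 2.1 and \S3]{Ar89}. The factors in (d) are the ratios $L(0)/L(1)$ for the irreducible unitary representations of the Weil group of $\mathbb R$. There is no imaginary shift in $z$ because $\sigma$ has real infinitesimal character. For (b) see \cite[\S2]{Ar94a}, and also Lapid's appendix to \cite{MS}.

For $w\in W(A)$, compose $R_{w^{-1}Sw|S}$ with translation by a representative of $w$. This gives the Knapp--Stein unitary equivalence
\[
U(w,\sigma,\lambda)\colon\pi_S(\sigma,\lambda)\longrightarrow\pi_S(w\sigma,w\lambda),
\]
which is smooth in $\lambda$ on each $K$-type. The function $|r_\alpha|^{-2}$ is a constant multiple of the rank-one Plancherel density. So the next theorem is a restatement of the Knapp--Stein description of the Weyl group elements that act by scalars.

\begin{theorem}\label{thm-KS}
\textup{(See \cite[\S13]{KS} and \cite[Chapter XIV]{Kn}.)}
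Suppose that $r_\alpha(\sigma,\cdot)$ has a pole along the hyperplane $\alpha^\perp$. Then the pole is simple, the reflection $s_\alpha$ belongs to $W(A)$ and fixes the class of $\sigma$, and $U(s_\alpha,\sigma,\lambda)$ is a scalar for every $\lambda\in\alpha^\perp$.
\end{theorem}

\subsection*{The Fourier Transform of the Schwartz Algebra}

Choose one $S$ for each conjugacy class of Levi subgroups $MA$, and one $\sigma$ in each equivalence class. A family of operators $\Phi(\sigma,\lambda)$ on the spaces $H_S(\sigma)$ is \emph{rapidly decreasing} if its blocks $e_\gamma\Phi e_{\gamma'}$ are smooth in $\lambda$ and all the seminorms
\begin{equation}\label{eq-semi}
\sup_{\sigma,\lambda,\gamma,\gamma'}(1+|\sigma|+|\lambda|+|\gamma|+|\gamma'|)^m\,\|D\,e_\gamma\Phi(\sigma,\lambda)e_{\gamma'}\|
\end{equation}
are finite. It is \emph{symmetric} if
\[
U(w,\sigma,\lambda)\,\Phi(\sigma,\lambda)=\Phi(w\sigma,w\lambda)\,U(w,\sigma,\lambda)\qquad(w\in W(A)).
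\]

\begin{theorem}\label{thm-arthur}
\textup{(Arthur \cite{Ar75}.)}
The map $f\mapsto\{\pi_S(\sigma,\lambda)(f)\}$ is a topological isomorphism from $\CC(G)$ onto the space of rapidly decreasing symmetric families.
\end{theorem}

\begin{remark}
The article \cite{Ar75} is a short account, and the detailed proof is in Arthur's notes \cite{ArN}. The theorem is restated and used in \cite{Ar94b} and \cite[Theorem 2.6.1]{BP}. We need it in full, not only for $K$-finite functions.
\end{remark}

\begin{definition}
We shall call $\lambda\in\fa^*$ \emph{generic} if it is orthogonal to no root of $A$ in $G$ and has trivial stabilizer in $W(A)$. A representation of $G$ or of $L$ is \emph{generic} if it is equivalent to some $\pi_S(\sigma,\lambda)$ or $\pi^L_Q(\sigma,\lambda)$ with $\lambda$ generic. In both cases the roots and the Weyl group are those of $G$.
\end{definition}

Generic representations are irreducible. The generic $\lambda$ are dense, so the generic representations separate the points of $\CC(G)$ and of $\CC(L)$.

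\section{Structure of the Schwartz Bimodule}

Let $\tau$ be a tempered unitary representation of $L$ on $H_\tau$. The smooth vectors in the unitarily induced representation $\Ind_P^GH_\tau$ form the module $\Ind_P^GH_\tau^\infty$. For $h\in\CC(G/N)$ and $a\in\CC(\Nb\bs G)$, define bounded operators
\begin{align*}
\hat h(\tau)&\colon H_\tau\longrightarrow\Ind_P^GH_\tau,&(\hat h(\tau)v)(g)&=\tau(h_g)v,\\
\hat a(\tau)&\colon\Ind_{\Pb}^GH_\tau\longrightarrow H_\tau,&\hat a(\tau)\psi&=\int_K\tau(a^k)\psi(k)\,dk.
\end{align*}
The operator $\hat a(\tau)$ is the adjoint of $\widehat{a^*}(\tau)$. The actions of $G$ and $L$ on $h$ and $a$ correspond to composition with the representations on the source and target. The transforms at generic $\tau$ determine $h$ and $a$.

When $\tau=\pi_Q^L(\sigma,\lambda)$, induction in stages identifies $\Ind_P^G\tau$ with $\pi_{QN}(\sigma,\lambda)$. We can now give the smooth counterpart of \cite[Theorem 7.5]{CCH1}.

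\begin{proposition}\label{prop-structure}
Choose representatives $(Q,\sigma)$ for $L$ as in Theorem~\ref{thm-arthur}, in any way. The map $h\mapsto\{\hat h(\pi_Q^L(\sigma,\lambda))\}$ is a topological isomorphism from $\CC(G/N)$ onto the space of families
\[
\Phi(\sigma,\lambda)\colon H_Q^L(\sigma)\longrightarrow H_{QN}(\sigma)
\]
such that
\begin{enumerate}[\rm (a)]
\item the seminorms \eqref{eq-semi} are finite, where now $\gamma\in\widehat K$ and $\gamma'\in\widehat{K_L}$; and
\item $\Ind_P^G(U)\,\Phi(\sigma,\lambda)=\Phi(w\sigma,w\lambda)\,U$ for all the Knapp--Stein operators $U=U(w,\sigma,\lambda)$ of $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm-arthur} for $L$, an element of $\CC(G/N)$ is the same as a smooth, $K_L$-equivariant map $k\mapsto\Phi_k$ into the space of rapidly decreasing symmetric families for $L$. Put $(\Phi v)(k)=\Phi_kv$. Equivariance says that $\Phi$ takes values in the induced space, and symmetry is condition (b).

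It remains to compare seminorms. A map from $K$ to a Fr\'echet space is smooth exactly when its isotypical components decrease rapidly, uniformly on $K$, and this condition also describes the topology. A $\gamma$-isotypical vector $\varphi$ in the induced space satisfies
\[
\|\varphi\|_{L^2(K)}\le\sup_k\|\varphi(k)\|\le\dim\gamma\cdot\|\varphi\|_{L^2(K)}.
\]
Its values lie in $K_L$-types that occur in $\gamma$, and these have norm at most $|\gamma|$. So the two systems of seminorms are equivalent.
\end{proof}

Let $\tau$ be generic and put $\tau_z=\tau\otimes\delta^z$. For large $\operatorname{Re}z$ the integral
\[
(J(\tau_z)\varphi)(g)=\int_{\Nb}\varphi(g\nb)\,d\nb
\]
converges and intertwines $\Ind_P^G\tau_z$ with $\Ind_{\Pb}^G\tau_z$. In the compact picture it continues meromorphically in $z$, as a family of continuous operators on smooth vectors \cite[\S10.1]{Wa2}.

If $\tau=\pi_Q^L(\sigma,\lambda)$, then on $K$-finite vectors $J(\tau_z)$ is the restriction of $J_{Q\Nb|QN}(\sigma,\cdot)$ to a complex line through $\lambda$. By Theorem~\ref{thm-norm} it is regular at $z=0$ on those vectors, and hence by density on all smooth vectors. We obtain an invertible intertwining operator
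\begin{equation}\label{eq-J}
J(\tau)=r(\tau)R(\tau)\colon\Ind_P^GH_\tau\longrightarrow\Ind_{\Pb}^GH_\tau,
\end{equation}
where $r(\tau)=r_{Q\Nb|QN}(\sigma,\lambda)\ne0$ and $R(\tau)=R_{Q\Nb|QN}(\sigma,\lambda)$ is unitary.

The operator $J(\tau)$ is natural for unitary equivalences in $\tau$, because the integral is. The Weyl group of $A$ in $L$ permutes the roots in $\mathfrak n$, so by Theorem~\ref{thm-norm}(c) the scalar $r(\tau)$ depends only on the class of $\tau$. Hence $R(\tau)$ is natural too.

\begin{corollary}\label{cor-opposite}
There is a topological isomorphism of bimodules $h\mapsto h^\sharp$ from $\CC(G/N)$ to $\CC(G/\Nb)$ such that $\widehat{h^\sharp}(\tau)=R(\tau)\hat h(\tau)$ for generic $\tau$. Consequently $\Res^G_P\cong\Res^G_{\Pb}$.
\end{corollary}

\begin{proof}
Composition with $R_{Q\Nb|QN}$ is continuous for the seminorms in Proposition~\ref{prop-structure}(a), by Theorem~\ref{thm-norm}(b). It preserves condition (b) of the proposition at generic $\lambda$ by naturality, and so at all $\lambda$ by continuity. It commutes with both group actions, and $R_{QN|Q\Nb}$ gives the inverse. Applying $*$ gives $\CC(N\bs G)\cong\CC(\Nb\bs G)$.
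\end{proof}

\section{Construction of the Counit}

For a generic representation $\pi$ of $G$, let $\cT(\pi)$ be the set of classes of irreducible tempered representations $\tau$ of $L$ with $\Ind_P^G\tau\cong\pi$. We begin by parametrizing this set independently of $\sigma$ and $\lambda$.

Given $MA$, choose a set $\mathcal W$ of representatives for
\[
K_L\,\bs\,\{w\in K:wMAw^{-1}\subseteq L\}\,/\,(K\cap M)
\]
such that each $wMAw^{-1}$ contains $A_0$. It is finite, possibly empty, because $W(A)$ is finite and only finitely many Levi subgroups contain $A_0$. For each $w\in\mathcal W$ choose a parabolic subgroup $Q_w$ of $L$ with Levi factor $wMAw^{-1}$, and put
\[
\tau_w=\pi^L_{Q_w}(w\sigma,w\lambda).
\]

\begin{lemma}\label{lem-param}
If $\pi=\pi_S(\sigma,\lambda)$ is generic, then $w\mapsto\tau_w$ is a bijection from $\mathcal W$ to $\cT(\pi)$. In particular every member of $\cT(\pi)$ is generic.
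\end{lemma}

\begin{proof}
By Theorem~\ref{thm-class}, each $\tau_w$ is irreducible and induces to $\pi$. Any $\tau\in\cT(\pi)$ is a summand of some $\pi_Q^L(\sigma',\lambda')$. Then $\pi$ is a summand of $\pi_{QN}(\sigma',\lambda')$, so $(\sigma',\lambda')$ is $K$-conjugate to $(\sigma,\lambda)$. It is therefore $K_L$-conjugate to $(w\sigma,w\lambda)$ for some $w\in\mathcal W$, and $\tau\cong\tau_w$.

If $\tau_w\cong\tau_{w'}$, then Theorem~\ref{thm-class} for $L$ gives $k\in K_L$ such that $w'^{-1}kw$ normalizes $A$ and fixes $\lambda$. This element lies in $K\cap M$ because $\lambda$ is generic, so $w=w'$.
\end{proof}

\begin{definition}
Let $\pi$ be generic. For each $\tau\in\cT(\pi)$ choose a unitary equivalence $T_\tau\colon\pi\to\Ind_P^G\tau$. For $h\in\CC(G/N)$ and $a\in\CC(\Nb\bs G)$, put
\begin{equation}\label{eq-Phi}
\Phi_{h,a}(\pi)=\sum_{\tau\in\cT(\pi)}T_\tau^{-1}\,\hat h(\tau)\,\hat a(\tau)\,J(\tau)\,T_\tau.
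\end{equation}
\end{definition}

By Schur's lemma and naturality, the sum does not depend on the operators $T_\tau$ or on the representatives $\tau$. It is therefore compatible with every unitary equivalence between generic representations. In particular, the family
\[
\Phi(\sigma,\lambda)=\Phi_{h,a}(\pi_S(\sigma,\lambda))
\]
is symmetric on the set of generic $\lambda$. We are going to show that it extends to a rapidly decreasing family. Put
\[
\Delta(\lambda)=\prod_\alpha\langle\lambda,\alpha\rangle,
\]
where the product is over the reduced roots that are positive for $S$.

\begin{lemma}\label{lem-estimate}
The family $\Delta\Phi$ extends to a rapidly decreasing family on all of $\fa^*$. Each of its seminorms is bounded by the product of a continuous seminorm of $h$ and a continuous seminorm of $a$.
\end{lemma}

\begin{proof}
For $w\in\mathcal W$, let $S_w=w^{-1}Q_wNw$ and $S'_w=w^{-1}Q_w\Nb w$. Both belong to $\cP(MA)$. Translation by $w$ and induction in stages give unitary equivalences
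\[
t_w\colon\pi_{S_w}(\sigma,\lambda)\to\Ind_P^G\tau_w\quad\text{and}\quad t'_w\colon\pi_{S'_w}(\sigma,\lambda)\to\Ind_{\Pb}^G\tau_w
\]
that are independent of $\lambda$ in the compact picture. Comparing the defining integrals, we find that $J(\tau_w)t_w=c_wt'_wJ_{S'_w|S_w}$, where $c_w>0$ depends only on Haar measures. Taking $T_{\tau_w}=t_wR_{S_w|S}$ in \eqref{eq-Phi}, we get
\begin{equation}\label{eq-explicit}
\Phi=\sum_{w\in\mathcal W}c_w\,r_{S'_w|S_w}\cdot R_{S|S_w}\,t_w^{-1}\,\hat h(\tau_w)\,\hat a(\tau_w)\,t'_w\,R_{S'_w|S}.
\end{equation}

The operators $R$, $t_w$ and $t'_w$ commute with $K$. So the $(\gamma,\gamma')$-block of each term is obtained by inserting $e_\gamma\hat h(\tau_w)$ and $\hat a(\tau_w)e_{\gamma'}$. Apply Proposition~\ref{prop-structure} to $h$ and to $a^*$, and sum over $K_L$-types. We find that all $\lambda$-derivatives of these two operators decrease rapidly in $(\sigma,\lambda,\gamma)$ and in $(\sigma,\lambda,\gamma')$ respectively, with bounds given by seminorms of $h$ and $a$. The derivatives of the operators $R$ grow at most polynomially, by Theorem~\ref{thm-norm}(b).

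It remains to bound the scalars. Factors of the first two kinds in Theorem~\ref{thm-norm}(d) are holomorphic and bounded on the strip $|\operatorname{Re}z|\le\frac14$, uniformly in $j$, and they do not vanish at $z=0$. So by Theorem~\ref{thm-KS} each $r_\alpha$ has at most one factor of the third kind. The function
\[
z\,\Gamma(z)/\Gamma(z+\tfrac12)=\Gamma(z+1)/\Gamma(z+\tfrac12)
\]
is holomorphic and $O(1+|z|)$ on the same strip. By Cauchy's estimates, every derivative of $\langle\lambda,\alpha\rangle r_\alpha(\sigma,\lambda)$ is polynomially bounded in $\lambda$, uniformly in $\sigma$. At most one of $r_\alpha$ and $r_{-\alpha}$ occurs in $r_{S'_w|S_w}$, so the same is true of $\Delta\,r_{S'_w|S_w}$. Leibniz's rule completes the proof.
\end{proof}

\begin{lemma}\label{lem-cancel}
The extension of $\Delta\Phi$ vanishes on every root hyperplane.
\end{lemma}

\begin{proof}
Fix $\sigma$ and a reduced root $\alpha$. Let $\lambda_0\in\alpha^\perp$ lie on no other root hyperplane; such points are dense in $\alpha^\perp$. By Lemma~\ref{lem-estimate}, the blocks of
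\[
\Theta(\lambda)=\langle\lambda,\alpha\rangle\,\Phi(\sigma,\lambda)
\]
extend smoothly to a neighborhood of $\lambda_0$. It suffices to show that $\Theta(\lambda_0)=0$.

If neither $r_\alpha$ nor $r_{-\alpha}$ has a pole along $\alpha^\perp$, then every term of \eqref{eq-explicit} is smooth near $\lambda_0$, and we are done. Otherwise Theorem~\ref{thm-KS} applies. Write $U(\lambda)=U(s_\alpha,\sigma,\lambda)$. Since $\Phi$ is symmetric and $s_\alpha$ changes the sign of $\langle\lambda,\alpha\rangle$,
\[
\Theta(s_\alpha\lambda)\,U(\lambda)=-U(\lambda)\,\Theta(\lambda)
\]
for generic $\lambda$. Let $\lambda$ tend to $\lambda_0$, block by block. Since $s_\alpha\lambda_0=\lambda_0$ and $U(\lambda_0)$ is a nonzero scalar, we get $\Theta(\lambda_0)=-\Theta(\lambda_0)$.
\end{proof}

\begin{lemma}\label{lem-divide}
Division by $\Delta$ maps the rapidly decreasing families that vanish on all root hyperplanes continuously into the rapidly decreasing families.
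\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector, and suppose that $\Psi$ vanishes on $\xi^\perp$. Where $|\langle\lambda,\xi\rangle|\ge1$, estimate $\Psi/\langle\lambda,\xi\rangle$ and its derivatives by Leibniz's rule. Elsewhere, use
\[
\frac{\Psi(\sigma,\lambda)}{\langle\lambda,\xi\rangle}=\int_0^1(\partial_\xi\Psi)\bigl(\sigma,\lambda-t\langle\lambda,\xi\rangle\xi\bigr)\,dt,
\]
in which the argument stays within distance one of $\lambda$. The constants in these estimates do not depend on $\sigma$, $\gamma$ or $\gamma'$. By continuity the quotient still vanishes on the other root hyperplanes, so we may divide by the factors of $\Delta$ one at a time.
\end{proof}

\begin{theorem}\label{thm-counit}
There is a unique continuous map of $G$-bimodules
\[
\varepsilon\colon\CC(G/N)\otimes_L\CC(\Nb\bs G)\longrightarrow\CC(G)
\]
such that $\pi(\varepsilon(h\otimes a))=\Phi_{h,a}(\pi)$ for every generic $\pi$.
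\end{theorem}

\begin{proof}
By the last three lemmas, $\Phi$ extends to a rapidly decreasing family that depends continuously on $(h,a)$. The extension is symmetric by continuity. So by Theorem~\ref{thm-arthur} it is the Fourier transform of a unique element of $\CC(G)$, and this element depends continuously on $(h,a)$. Formula \eqref{eq-Phi} shows that $\Phi_{h\ell,a}=\Phi_{h,\ell a}$ and $\Phi_{gh,ag'}(\pi)=\pi(g)\Phi_{h,a}(\pi)\pi(g')$.
\end{proof}

\begin{example}
Let $G$ be complex, let $P$ be a Borel subgroup, and let $h$ and $a$ be $K$-invariant. Their transforms are then scalar Schwartz functions on $\fa^*$. The operator $J$ acts on the spherical vector by a constant multiple of $1/\Delta$. So the spherical transform of $\varepsilon(h\otimes a)$ is a constant multiple of
\[
\frac1{\Delta(\lambda)}\sum_{w\in W(A)}\det(w)\,\hat h(w\lambda)\,\hat a(w\lambda).
\]
This is the divided difference operator of the longest Weyl group element, applied to $\hat h\hat a$.
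\end{example}

\section{The Second Adjoint Theorem}

In this section we shall write $\Ind=\Ind_P^G$ and $\Res=\Res^G_{\Pb}$. By Lemma~\ref{lem-ind} and Theorem~\ref{thm-counit} there is a natural morphism
\[
\varepsilon_X\colon\Ind\Res X\longrightarrow X,\qquad h\otimes a\otimes x\longmapsto\varepsilon(h\otimes a)\,x.
\]
We shall show that $\eta$ and $\varepsilon$ satisfy the unit-counit identities. The point is that only one term of \eqref{eq-Phi} is visible on the open cell.

\begin{lemma}\label{lem-key}
Let $\tau$ and $\tau'$ be generic representations of $L$, and let $v\in H_\tau^\infty$.
\begin{enumerate}[\rm (a)]
\item $(J(\tau)\varphi_v)(e)=v$.
\item If $\tau\not\cong\tau'$ and $T\colon\Ind\tau\to\Ind\tau'$ is a unitary equivalence, then $(J(\tau')T\varphi_v)(e)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\varphi_{v,z}\in\Ind\tau_z$ by the formula for $\varphi_v$, with $\tau_z$ in place of $\tau$. Its restriction to $K$ is an entire function of $z$ with values in the smooth vectors. For large $\operatorname{Re}z$ we have
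\[
(J(\tau_z)\varphi_{v,z})(e)=\int_{\Nb}u(\nb)v\,d\nb=v,
\]
and (a) follows by analytic continuation.

For (b), the map $\beta(\varphi)=(J(\tau')T\varphi)(e)$ satisfies the hypothesis of Lemma~\ref{lem-cell}. So $v\mapsto\beta(\varphi_v)$ is a morphism from $H_\tau^\infty$ to $H_{\tau'}^\infty$. It is zero, because inequivalent irreducible unitary representations have inequivalent irreducible $(\mathfrak l,K_L)$-modules.
\end{proof}

\begin{proposition}\label{prop-tri1}
For every tempered $L$-module $V$, the composition $\varepsilon_{\Ind V}\circ\Ind(\eta_V)$ is the identity of $\Ind V$.
\end{proposition}

\begin{proof}
The composition is natural in $V$. The images of the maps $\Ind\CC(L)\to\Ind V$ induced by the morphisms $b\mapsto bv$ span a dense subspace. So it suffices to treat $V=\CC(L)$. The maps $h\mapsto\hat h(\tau)v$, for $\tau$ generic and $v\in H_\tau^\infty$, are induced by morphisms $\CC(L)\to H_\tau^\infty$, and they separate the points of $\Ind\CC(L)$. So it suffices to treat $V=H^\infty_\tau$ with $\tau$ generic.

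Let $\pi=\Ind\tau$ and $X=\Ind H_\tau^\infty$, and take $T_\tau$ to be the identity. We claim that for all $x\in X$,
\begin{equation}\label{eq-claim}
\varepsilon_X(h\otimes q(x))=\sum_{\tau'\in\cT(\pi)}T_{\tau'}^{-1}\,\hat h(\tau')\bigl[(J(\tau')T_{\tau'}x)(e)\bigr].
\end{equation}
If $x=fx_0$ with $f\in\CC(G)$, then the left side is $\Phi_{h,p(f)}(\pi)x_0$, and the claim follows from \eqref{eq-Phi} and \eqref{eq-pair}. Such vectors span a dense subspace of $X$, and both sides are continuous in $x$. This proves the claim.

Now put $x=\varphi_v$. The left side of \eqref{eq-claim} is the image of $h\otimes v$ under our composition. By Lemma~\ref{lem-key} the right side is $\hat h(\tau)v=h\otimes v$.
\end{proof}

\begin{proposition}\label{prop-tri2}
For every tempered $G$-module $X$, the composition $\Res(\varepsilon_X)\circ\eta_{\Res X}$ is the identity of $\Res X$.
\end{proposition}

\begin{proof}
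By naturality with respect to the morphisms $f\mapsto fx$, it suffices to treat $X=\CC(G)$. Then $\Res X=\CC(\Nb\bs G)$, $q=p$ and $\varepsilon_X=\varepsilon$. Since $q$ is natural, the composition sends $a$ to $p(f)$, where
\[
f=\varepsilon(\varphi_a)\quad\text{and}\quad\varphi_a\in\Ind\CC(\Nb\bs G).
\]
We must show that $p(f)=a$.

Let $\tau$ be generic, let $\pi=\Ind\tau$, take $T_\tau$ to be the identity, and fix a smooth vector $x$ for $\pi$. For $\tau'\in\cT(\pi)$, define a morphism of $L$-modules
\[
m_{\tau'}\colon\CC(\Nb\bs G)\longrightarrow H_{\tau'}^\infty,\qquad m_{\tau'}(a')=\widehat{a'}(\tau')J(\tau')T_{\tau'}x.
\]
For every $\varphi\in\Ind\CC(\Nb\bs G)$ we have
\[
\pi(\varepsilon(\varphi))x=\sum_{\tau'}T_{\tau'}^{-1}(m_{\tau'}\circ\varphi).
\]
Indeed, for $\varphi=h\otimes a'$ this is \eqref{eq-Phi}, and the general case follows by continuity. Moreover $m_{\tau'}\circ\varphi_a=\varphi_{m_{\tau'}(a)}$. Using \eqref{eq-pair} and then Lemma~\ref{lem-key}, we obtain
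\begin{align*}
\widehat{p(f)}(\tau)J(\tau)x&=\bigl(J(\tau)\pi(f)x\bigr)(e)\\
&=\sum_{\tau'}\bigl(J(\tau)T_{\tau'}^{-1}\varphi_{m_{\tau'}(a)}\bigr)(e)=m_\tau(a)=\hat a(\tau)J(\tau)x.
\end{align*}
Since $J(\tau)$ is invertible, $p(f)$ and $a$ have the same transform at every generic $\tau$. So they are equal.
\end{proof}

The two propositions together give our main result.

\begin{theorem}\label{thm-main}
Let $G$ be a real reductive group and let $P=LN$ be a parabolic subgroup. On the categories of tempered modules, $\Res^G_{\Pb}$ is right adjoint to $\Ind_P^G$, with unit $\eta$ and counit $\varepsilon$. That is, $T\mapsto\Res^G_{\Pb}(T)\circ\eta_V$ is a bijection
\[
\Hom_G(\Ind_P^GV,X)\stackrel\cong\longrightarrow\Hom_L(V,\Res^G_{\Pb}X)
\]
for all tempered modules $V$ and $X$. \qed
\end{theorem}

\begin{corollary}
The functor $\Res^G_P$ is both left and right adjoint to $\Ind_P^G$ on the categories of tempered modules.
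\end{corollary}

\begin{proof}
Combine Proposition~\ref{prop-frob} for $P$, Theorem~\ref{thm-main} and Corollary~\ref{cor-opposite}.
\end{proof}

\begin{corollary}
If $0\to X'\to X\to X''\to0$ is an exact sequence of tempered $G$-modules, then
\[
0\to\Res^G_PX'\to\Res^G_PX\to\Res^G_PX''\to0
\]
is exact.
\end{corollary}

\begin{proof}
In the category of tempered modules, kernels are the usual ones and cokernels are quotients by the closure of the image. By the open mapping theorem, $X'$ is the kernel of $X\to X''$ and $X''$ is the cokernel of $X'\to X$. Being a right adjoint, $\Res_P^G$ preserves the kernel, and in particular the image of $\Res^G_PX'$ is closed. Being a left adjoint, it preserves the cokernel.
\end{proof}

\begin{remark}
Suppose that $X$ has finite length, with underlying $(\mathfrak g,K)$-module $X_K$. The $(\mathfrak l,K_L)$-module $X_K/\bar{\mathfrak n}X_K$ has finite length, and after a twist by $\delta^{1/2}$ it maps equivariantly onto a dense subspace of $\Res^G_{\Pb}X$. So $\Res^G_{\Pb}X$ has finite length too. Theorem~\ref{thm-main} therefore restricts to an adjunction between representations of finite length, which is the setting of \cite{YD}.
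\end{remark}

\section{Relation to the C*-Algebraic Inner Product}

We conclude by comparing $\varepsilon$ with the secondary inner product of \cite[Section 8]{CCH1}. The space $\CC(G/N)$ is dense in $C^*_r(G/N)$, and the isomorphism of \cite[Theorem 7.5]{CCH1} is $h\mapsto\hat h$. For $\tau=\pi^L_Q(\sigma,\lambda)$, put
\[
\omega(\tau)=|W_\sigma(L)|\,/\,|W_\sigma(G)|,
\]
where $W_\sigma(L)$ and $W_\sigma(G)$ are the stabilizers of $\sigma$ in the Weyl groups of $A$ in $L$ and in $G$.

\begin{proposition}
Let $h_1,h_2\in\CC(G/N)$. The secondary inner product $\langle h_1^*,h_2^*\rangle_{C^*_r(G)}$ belongs to $\CC(G)$, and depends continuously on $h_1$ and $h_2$. For generic $\pi$,
\begin{align*}
\pi\bigl(\langle h_1^*,h_2^*\rangle_{C^*_r(G)}\bigr)&=\sum_{\tau\in\cT(\pi)}\omega(\tau)\,T_\tau^{-1}\hat h_1(\tau)\hat h_2(\tau)^*T_\tau,\\
\pi\bigl(\varepsilon(h_1\otimes(h_2^\sharp)^*)\bigr)&=\sum_{\tau\in\cT(\pi)}r(\tau)\,T_\tau^{-1}\hat h_1(\tau)\hat h_2(\tau)^*T_\tau.
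\end{align*}
\end{proposition}

\begin{proof}
The second formula follows from \eqref{eq-Phi}, \eqref{eq-J} and Corollary~\ref{cor-opposite}.

On the $[Q,\sigma]$-summand, the inner product is by definition the average of $\hat h_1\hat h_2^*$ over $W_\sigma(G)$. The terms in the average depend only on cosets of $W_\sigma(L)$. At $\pi=\pi_{QN}(\sigma,\lambda)$, these cosets parametrize the members of $\cT(\pi)$ that lie in the $(Q,\sigma)$-principal series of $L$. Adding over the summands gives the first formula.

Finally, expand the first formula as in \eqref{eq-explicit}. The scalar coefficients are now bounded and independent of $\lambda$. So the estimates in the proof of Lemma~\ref{lem-estimate} show, without any division, that the family is rapidly decreasing and depends continuously on $h_1$ and $h_2$. It is symmetric, so Theorem~\ref{thm-arthur} applies.
\end{proof}

The two constructions therefore differ only in their scalar weights. The positive, bounded weight $\omega$ gives an inner product that extends to the $C^*$-algebraic completions, and it leads to the Hilbert space adjunction of \cite{CCH2}. That adjunction concerns bounded operators, and is not formally a special case of Theorem~\ref{thm-main}. The weight $r$ has poles, whose cancellation uses differentiability in $\lambda$, and it gives the adjunction for all tempered modules.

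\end{document}
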